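\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{NN}[thm]{}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ep}{\epsilon}
\newcommand{\dt}{\delta}
\newcommand{\CA}{$C^*$-algebra}
\newcommand{\SCA}{$C^*$-subalgebra}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\LAff}{\operatorname{LAff}}
\newcommand{\Her}{\operatorname{Her}}
\newcommand{\Ped}{\operatorname{Ped}}
\newcommand{\Cu}{\operatorname{Cu}}
\newcommand{\QT}{\widetilde{QT}}
\newcommand{\wtd}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\GLD}{\overline{GL(\wtd D)}}

\title{Stable rank one directly from strict comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
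\maketitle

\begin{abstract}
Let $A$ be a $\sigma$-unital non-elementary simple \CA\ which has strict
comparison and is not purely infinite. By a theorem of Lin, $A$ has tracial
approximate oscillation zero exactly when its rank map $\Gamma$ is surjective,
and $A$ then has stable rank one. We give a short proof which uses only basic
properties of Cuntz comparison. Stable rank one is obtained first, from strict
comparison alone, by adding elements of small rank one at a time.
Quasitraces are not assumed to be traces.
\end{abstract}

\section{Introduction}

A positive element $a$ in the stabilization of a simple \CA\ $A$ has a rank
$d_\tau(a)$ at each densely defined 2-quasitrace $\tau$. Strict comparison says
that strict inequalities between ranks imply Cuntz subequivalence. Surjectivity
of the rank map $\Gamma:\Cu(A)\to\LAff_+(\QT(A))$ says that all conceivable rank
functions occur. Both properties hold for finite simple \CA s which absorb the
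Jiang--Su algebra ${\cal Z}$ (\cite{R3}, \cite{ERS}). Such algebras also have
stable rank one, that is, the invertible elements are dense in their
unitizations. This is due to R\o rdam \cite{R3} in the unital case and, after
work of Robert \cite{Rob2}, to Fu, Li and Lin \cite{FLL} in general.

Lin \cite{Lin} showed that these two properties already suffice for stable rank
one. His result involves tracial approximate oscillation zero, a condition
introduced by Fu and Lin \cite{FL}, which asks that positive elements be
tracially close to elements with nearly continuous rank.
Our purpose is to give a simple proof of it.

\begin{thm}[{\cite[Theorem 1.1]{Lin}}]\label{MT}
Suppose that $A$ is a $\sigma$-unital non-elementary simple \CA\ which has
strict comparison and is not purely infinite. The conditions

{\rm (1)} $\Gamma:\Cu(A)\to\LAff_+(\QT(A))$ is surjective,

{\rm (2)} $A$ has tracial approximate oscillation zero

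\noindent
are equivalent, and each of them implies that $A$ has stable rank one.
\end{thm}

The proof in \cite{Lin} derives (2) from (1) by means of an embedding theorem
for Hilbert modules and an inductive decomposition of hereditary subalgebras.
The converse and the assertion about stable rank are then taken from
\cite[Theorems 7.11 and 9.4]{FL}. These depend on a study of the tracial
sequence algebra, including its real rank and, for the stable rank, a matricial
approximation property. We use none of these results. Instead we begin with the
stable rank, for which neither (1) nor (2) is needed.

\begin{thm}\label{MT2}
If a simple \CA\ has strict comparison and is not purely infinite, then it has
stable rank one.
\end{thm}

The idea is as follows. Let $b$ be a nonzero positive element. If $x$ is a limit
of invertible elements, $xb=0$, and $y$ has small rank compared with $b$, then
$x+y$ is again a limit of invertible elements. If also $yb=0$, the step can be
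repeated, and the permitted rank does not shrink. By simplicity, finitely many
steps lead from $|x|$ to a point as close as we wish to any given $x$ with
$xb=0$.

Separable non-elementary simple \CA s of stable rank one have surjective
$\Gamma$ (\cite{Th1}, \cite[Theorem 7.14]{APRT}). This theorem plays no part in
the proofs of Theorems \ref{MT} and \ref{MT2}, but together with them it gives:

\begin{cor}\label{CM}
If the algebra $A$ in Theorem \ref{MT} is separable, then {\rm (1)} and
{\rm (2)} both hold.
\end{cor}

The closest recent work is that of Thiel \cite{Th2}, who shows that strict
comparison \emph{by traces} implies almost divisibility for non-elementary simple
\CA s. Combined with Lin's theorem, this gives Theorem \ref{MT2} for
$\sigma$-unital algebras whose quasitraces are traces. Thiel also exploits a full
element of small rank, but his argument needs additivity of the trace, which
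quasitraces may lack \cite{OAI}. Fu \cite{Fu} obtains (2) for separable simple
algebras of stable rank one, using \cite{APRT} and the techniques of \cite{Lin}.

Several ingredients below are borrowed. Approximating by zero divisors and then
using nilpotent elements is R\o rdam's method (\cite{R1}, \cite{R3}; see also
\cite{Rob2}). That (1) implies (2) in the presence of stable rank one is known
\cite[Theorem 5.10]{FL}; we include a short proof. For the converse we pass from
approximate to exact ranks as in \cite{BPT} and \cite{DT}, and we adapt the
classical density argument for simple dimension groups (see \cite{G}).
The new points are the iteration described above and the observation that (2)
gives Riesz interpolation directly in a group of continuous functions.

Section 2 lists the definitions and standard facts that we use.
Theorem \ref{MT2} is proved in Section 3, and Theorem \ref{MT} in Section 4.

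\section{Preliminaries}

Throughout, $A$ is a non-elementary simple \CA\ and $B=A\otimes{\cal K}$.
For $a\in B_+$ put $\Her(a)=\overline{aBa}$. For a \SCA\ $D\subset B$ we write
$\wtd D=D+\C1$, where $1$ is a unit adjoined to $B$. Whether or not $D$ is
unital, it has stable rank one if and only if $GL(\wtd D)$ is dense in $\wtd D$.
We write $\lesssim$ and $\sim$ for Cuntz subequivalence and equivalence. The
continuous function $f_\dt$ is $0$ on $[0,\dt/2]$, is $1$ on $[\dt,\infty)$, and
is linear in between.

\begin{df}
Let $\QT(A)$ be the cone of 2-quasitraces defined on the Pedersen ideal
$\Ped(B)$, with the topology of pointwise convergence. For $a\in B_+$ put
$\Gamma([a])(\tau)=d_\tau(a)=\lim_{\dt\to0}\tau(f_\dt(a))$.
The set $\LAff_+(\QT(A))$ consists of $0$ and the suprema of increasing
sequences of continuous, additive, homogeneous functions on $\QT(A)$ which are
strictly positive away from $0$.

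The algebra $A$ has \emph{strict comparison} if, for nonzero $a,b\in B_+$, we
have $a\lesssim b$ whenever $d_\tau(a)<d_\tau(b)$ for all nonzero
$\tau\in\QT(A)$. When $\QT(A)=\{0\}$ this makes $A$ purely infinite.
\end{df}

\emph{From now on we assume that $A$ has strict comparison and that
$\QT(A)\ne\{0\}$.}

Fix a nonzero $e_0\in\Ped(A)_+$. The set $T=\{\tau\in\QT(A):\tau(e_0)=1\}$ is a
compact convex base of $\QT(A)$ (see \cite[Theorem 4.4]{ERS} and
\cite[Section 2]{FL}). Let $\Aff(T)$ be the Banach space of continuous real affine
functions on $T$. We write $\wh a$ and $d(a)$ for the functions
$\tau\mapsto\tau(a)$ and $\tau\mapsto d_\tau(a)$ on $T$, and we call $d(a)$ a
\emph{rank function}. An inequality between functions, strict or not, is meant
at every point of $T$.

\begin{df}\label{Dosc}
For $b\in\Ped(B)_+$ and $x\in\Ped(B)$ put
\[
\omega(b)=\lim_{\dt\to0}\,\sup_T\big(d(b)-\wh{f_\dt(b)}\big),\qquad
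\|x\|_{2,T}=\sup_{\tau\in T}\tau(x^*x)^{1/2}.
\]
We say that $A$ has \emph{tracial approximate oscillation zero} if, for all
$a\in\Ped(B)_+$ and $\ep>0$, some $b\in\Her(a)_+$ satisfies $\|b\|\le\|a\|$,
$\|a-b\|_{2,T}<\ep$ and $\omega(b)<\ep$.
\end{df}

This is the notion used in \cite{Lin}. (Here $\Her(a)$ is contained in $\Ped(B)$
and is its own Pedersen ideal. In \cite{Lin}, $T$ is replaced by another compact
set which generates the cone and omits $0$. This changes $\omega$ and the
2-norm only by bounded factors.)

\begin{NN}\label{facts}
We use the following standard facts, none of which depends on strict comparison.
Let $a,b,c\in B_+$.

\begin{enumerate}
\item[(F1)] (\cite{BH}, \cite{CEI}, \cite[Section 4]{ERS})
We have $d(a+b)\le d(a\oplus b)=d(a)+d(b)$, and $a\lesssim b$ implies
$d(a)\le d(b)$. Increasing sequences in $\Cu(A)$ have suprema, and $d$
preserves them. Also $\tau(a)=\int_0^\infty d_\tau((a-t)_+)\,dt$.

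\item[(F2)] If $a\in\Ped(B)$, then $\wh a\in\Aff(T)$ and $d(a)$ is bounded. In
general $\wh{f_\dt(a)}\nearrow d(a)$ as $\dt\searrow0$, so $d(a)$ is lower
semicontinuous. By simplicity every $\tau\in T$ is faithful, so $\inf_T d(a)>0$
if $a\ne0$. By compactness, if $g$ is continuous and $g<d(a)$, then
$g<\wh{f_{2\dt}(a)}\le d((a-\dt)_+)$ for all small $\dt>0$.

\item[(F3)] Every nonzero hereditary \SCA\ $D\subset B$ contains nonzero positive
elements $e$ with $\sup_T d(e)$ arbitrarily small. Indeed, take a nonzero
$a\in\Ped(D)_+$. By Glimm's lemma \cite[Proposition 3.10]{RR}, $\Her(a)$ contains
any prescribed number of orthogonal, Cuntz equivalent, nonzero positive elements.

\item[(F4)] (\cite[Proposition 2.4]{R2})
Let $a\lesssim b$ and $\ep>0$. Then $(a-\ep)_+\lesssim(b-\dt)_+$ for some
$\dt>0$, and there is $w\in B$ with $w^*w=f_\ep(a)$ and $ww^*\in\Her(b)$.
If $a$ and $b$ lie in a hereditary \SCA\ $D$ of stable rank one, then
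$(a-\ep)_+\in\Her(ubu^*)$ for some unitary $u\in\wtd D$.

\item[(F5)] (Axiom (O5); \cite{RW}, \cite[Proposition 5.1.1]{Rob1})
If $b\lesssim a$ and $\dt>0$, then there is $b'\in B_+$ with
$(b-\dt)_+\oplus b'\lesssim a\lesssim b\oplus b'$.

\item[(F6)] (Axiom (O6); \cite[Proposition 5.1.1]{Rob1})
If $a\lesssim b\oplus c$ and $\dt>0$, then there is $a'\in B_+$ with
$a'\lesssim a$, $a'\lesssim b$ and $(a-\dt)_+\lesssim a'\oplus c$.
\end{enumerate}
\end{NN}

\section{Strict comparison and stable rank one}

\begin{lem}\label{Lnil}
Let $C$ be a unital \CA, $a\in C_+$ and $v,w\in C$. If $v^2=w^2=0$ and
$va=aw=0$, then $a+vw\in\overline{GL(C)}$.
\end{lem}

\begin{proof}
For $t>0$,
\[
(1+t^{-1}v)(a+t^2)(1+t^{-1}w)=a+vw+t(v+w)+t^2.
\]
The three factors on the left are invertible. Let $t\to0$.
\end{proof}

\begin{lem}\label{Lstep}
Let $D\subset B$ be a hereditary \SCA, $b\in D_+$, and $x\in\GLD$ with $xb=0$.
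If $y\in D$ and $4d(y^*y)<d(b)$, then $x+y\in\GLD$.
\end{lem}

\begin{proof}
Suppose first that $x=a$ is positive. Put
\[
c=y^*y+yy^*,\qquad h=a+c,\qquad k_n=(1/n-h)_+\in\wtd D,\qquad
b_n=k_n^{1/2}b^2k_n^{1/2}\in D.
\]
Since $1/n\le k_n+a+c$ and $ab=0$, we have $b^2/n\le bk_nb+bcb$.
As $bk_nb\sim b_n$, this gives
\[
2d(c)\le4d(y^*y)<d(b)\le d(b_n)+d(c).
\]
Hence $d(c)<d(b_n)$, and $c\lesssim b_n$ by strict comparison.

Fix $\ep>0$. By (F4) there are $w_n$ with $w_n^*w_n=f_\ep(c)$ and
$w_nw_n^*\in\Her(b_n)$. These are contractions in $D$. They belong to
$\overline{k_n^{1/2}B}$, so $hw_n=\min(h,1/n)w_n$ has norm at most $1/n$.

Let $w$ be the class of $(w_n)$ in $C=l^\infty(\wtd D)/c_0(\wtd D)$.
Then $hw=0$. Since $a$, $c$ and $yy^*$ are dominated by $h$, we get
$aw=cw=y^*w=0$. In particular $w^*w^2=f_\ep(c)w=0$, so $w^2=0$.
The element $v=yw^*$ satisfies $va=0$ and $v^2=0$. By Lemma \ref{Lnil},
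\[
a+yf_\ep(c)=a+vw\in\overline{GL(C)}.
\]
A sequence representing an invertible element of $C$ is eventually invertible,
so $a+yf_\ep(c)\in\GLD$. Since $y^*y\le c$, letting $\ep\to0$ gives
$a+y\in\GLD$.

In general, let $g_n\to x$ with $g_n$ invertible, and write $g_n=u_n|g_n|$ with
$u_n\in\wtd D$ unitary. Then $u_n|x|\to x$. The positive case applies to $|x|$
and $u_n^*y$, because $|x|b=0$ and $(u_n^*y)^*(u_n^*y)=y^*y$. Therefore
\[
x+y=\lim_{n\to\infty}u_n(|x|+u_n^*y)\in\GLD.\qedhere
\]
\end{proof}

\begin{thm}\label{Tsr}
Every hereditary \SCA\ $D\subset B$ has stable rank one.
\end{thm}

\begin{proof}
Nonzero scalar multiples of elements of $1+D$ are dense in $\wtd D$. So it
suffices to show that a non-invertible $z\in1+D$ lies in $\GLD$. Replacing $z$
by $z^*$ if necessary, we may assume that $|z|$ is not invertible.
For $0<\ep<1$ put
\[
x=zf_\ep(|z|)\in1+D,\qquad b=(\ep/2-|z|)_+\in D_+.
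\]
Then $\|z-x\|\le\ep$, $b\ne0$ and $xb=0$. It remains to show that $x\in\GLD$.

The element $y=x-|x|$ lies in $D$, and $yb=0$. By (F2) and (F3) there is a
nonzero $e\in D_+$ with $4d(e)<d(b)$. Since $D$ is simple, $DeD$ spans a dense
subspace of $D$. As $y\in\overline{Dy}$, it follows that $y$ is a limit of
finite sums
\[
y_1+\dots+y_m,\qquad y_i=r_ies_iy\quad(r_i,s_i\in D).
\]
Each term satisfies $y_ib=0$ and $y_i^*y_i\lesssim e$. Now $|x|\in\GLD$, and every
partial sum $|x|+y_1+\dots+y_j$ annihilates $b$. Applying Lemma \ref{Lstep}
$m$ times, always with the same $b$, we get $|x|+y_1+\dots+y_m\in\GLD$.
Hence $x=|x|+y\in\GLD$.
\end{proof}

\noindent{\bf The proof of Theorem \ref{MT2}.}
Elementary \CA s have stable rank one. In the remaining case apply
Theorem \ref{Tsr} to $D=A\otimes e_{1,1}$.\qed

\section{Tracial approximate oscillation zero}

\begin{thm}\label{T12}
If $\Gamma$ is surjective, then $A$ has tracial approximate oscillation zero.
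\end{thm}

\begin{proof}
Let $a\in\Ped(B)_+$ with $\|a\|=1$, and let $0<\ep<1/3$. We find a contraction
$b\in\Her(a)_+$ with $\|a-b\|\le3\ep$ and $\omega(b)\le\ep$. This suffices,
because then $\|a-b\|_{2,T}^2\le9\ep^2\sup_Td(a)$.

If some $t\in(0,\ep)$ is not in the spectrum of $a$, take
$b=a\chi_{(t,\infty)}(a)$, for which $\omega(b)=0$. Otherwise, by faithfulness,
$g=\wh{f_\ep(a)}$ satisfies $d((a-\ep)_+)<g<d(a)$. Choose $c\in B_+$ with
$d(c)=g$. Then $(a-\ep)_+\lesssim c\lesssim a$. By (F4) and (F2), for small
$\dt>0$,
\[
(a-2\ep)_+\lesssim(c-\dt)_+\quad\text{and}\quad g-\ep<d((c-\dt)_+).
\]
By (F4) there is a contraction $c'\in\Her(a)_+$ with
$c'\sim f_{2\dt}(c)\sim(c-\dt)_+$. By Theorem \ref{Tsr} and (F4), after
conjugating $c'$ by a unitary of $\wtd{\Her(a)}$ we may assume that
$(a-3\ep)_+\in\Her(c')$. Put
\[
b=(a-3\ep)_++\ep c'.
\]
Then $\|b\|\le1$, $\|a-b\|\le3\ep$ and $b\sim c'$. Thus $g-\ep<d(b)\le g$,
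and (F2) gives $\omega(b)\le\ep$.
\end{proof}

\emph{In the next three lemmas we assume that $A$ has tracial approximate
oscillation zero.} Let $R$ be the set of continuous real functions on $T$ which
are uniform limits of rank functions. It is a closed additive submonoid of
$\Aff(T)$ consisting of nonnegative functions. Let $G=R-R$, and let
$\overline G$ be the closure of this group. We shall show that
$\overline G=\Aff(T)$.

\begin{lem}\label{Lsand}
If $a\in B_+$ and $g<d(a)$ with $g$ continuous, then $g<f\le d(a)$ for some
$f\in R$. In particular, $R$ contains strictly positive functions of
arbitrarily small norm.
\end{lem}

\begin{proof}
We claim that for each $\ep>0$ there are $b\lesssim a$ and a continuous
$g'\ge g$ with
\[
g'<d(b)<g'+2\ep.
\]
By (F2), choose $\dt,\eta>0$ such that $a'=(a-\dt)_+\in\Ped(B)$ satisfies
$g+\eta<d((a'-\dt)_+)$. Choose $b\in\Her(a')_+$ such that $\omega(b)<\ep$ and
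$h=a'-b$ satisfies $\|h\|_{2,T}^2<\dt^2\eta$.
Multiplying $a'-\dt\le b+(h-\dt)_+$ on both sides by $(a'-\dt)_+$ shows that
$(a'-\dt)_+\lesssim b+(h-\dt)_+$. By Chebyshev's inequality in $C^*(h)$,
\[
g+\eta<d(b)+d((h-\dt)_+)\le d(b)+\dt^{-2}\wh{h^2}<d(b)+\eta.
\]
So $g<d(b)$. Since $\omega(b)<\ep$, there is a continuous $k$ with
$k\le d(b)<k+\ep$. The claim holds with $g'=\max(g,k-\ep)$.

Start with $a_0=a$ and a continuous $g_0$ such that $g<g_0<d(a)$. Repeated use of
the claim gives $a_0\gtrsim a_1\gtrsim\cdots$ and continuous functions
$g_0\le g_1\le\cdots$ with $g_n<d(a_n)<g_n+1/n$ for $n\ge1$. The sequences
$g_n$ and $d(a_n)$ converge uniformly to a common limit, which is the required
$f$. For the last assertion take $g=0$ and use (F3).
\end{proof}

\begin{lem}\label{Lrank}
If $0<h_1\le h_2\le\cdots$ in $\overline G$, then $\sup_nh_n$ is a rank
function. In particular, every strictly positive element of $G$ is a rank
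function.
\end{lem}

\begin{proof}
We first show that every strictly positive $h\in\overline G$ lies in $R$.
As $R$ is closed, we may assume that $h=f-g$ with $f,g\in R$.
Let $0<2\ep<\min_T h$, and choose $a,b\in B_+$ with $|d(a)-f|<\ep$ and
$|d(b)-g|<\ep$. Then $b\lesssim a$ by strict comparison, and
$g-\ep<d((b-\dt)_+)$ for some $\dt>0$. By (F5) there is $b'$ with
\[
h-2\ep<d(a)-d(b)\le d(b')\le d(a)-d((b-\dt)_+)<h+2\ep.
\]
Thus $h\in R$.

Now choose $r_n\in R$ with $h_1>r_1>r_2>\cdots>0$ and $\|r_n\|\to0$.
The functions $k_n=h_n-r_n$ lie in $R$ and increase strictly to $\sup_nh_n$.
Approximating $k_{2n}$, we find $a_n$ with $k_{2n-1}<d(a_n)<k_{2n+1}$.
By strict comparison the classes $[a_n]$ increase. By (F1) their supremum has
rank $\sup_nh_n$.
\end{proof}

\begin{lem}\label{Lhalf}
{\rm (i)} If $g,p,q\in G$ and $\max(0,g)<\min(p,q)$, then some $s\in G$
satisfies $\max(0,g)<s<\min(p,q)$.

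{\rm (ii)} $\overline G$ is a real linear subspace of $\Aff(T)$.
\end{lem}

\begin{proof}
(i) Choose a strictly positive $r\in R$ with $\max(0,g)+2r<\min(p,q)$.
By Lemma \ref{Lrank} there are $a,b,c\in B_+$ with
\[
d(a)=p-2r,\qquad d(b)=q-2r,\qquad d(c)=p-2r-g.
\]
Then $d(a)<d(b)+d(c)$, so $a\lesssim b\oplus c$. Choose $\dt>0$ with
$d(a)-r<d((a-\dt)_+)$, and let $a'$ be given by (F6). Then
\[
g-r=d(a)-r-d(c)<d(a')\le\min(p,q)-2r.
\]
By Lemma \ref{Lsand} there is $f\in R$ with $g-r<f\le d(a')$. Take $s=f+r$.

(ii) Suppose that $h,u\in G$ and $0<h<2u$. Two applications of (i) give
$p,s\in G$ with
\[
\max(0,h-u)<p<\min(h,u),\qquad \max(0,h-u)<s<\min(p,h-p).
\]
Hence $0<h-2s<u$.

Now let $h\in G$ and $r\in R$ be strictly positive, and choose $n\ge1$ with
$h<2^nr$. Applying the preceding step successively with $u=2^{n-1}r,\dots,2r,r$,
we obtain $s\in G$ with $0<h-2s<r$. Since $r$ can be arbitrarily small,
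$h/2\in\overline G$. The strictly positive elements generate $G$, so the closed
group $\overline G$ is stable under halving. It is therefore stable under
multiplication by dyadic rationals, and hence by all real numbers.
\end{proof}

\begin{thm}\label{T21}
If $A$ has tracial approximate oscillation zero, then $\Gamma$ is surjective.
\end{thm}

\begin{proof}
Let $\varphi$ be a bounded linear functional on $\Aff(T)$ which vanishes on $G$.
Represent $\varphi$ by a signed measure on $T$, and take the barycentres of its
positive and negative parts. This gives $\alpha,\beta\ge0$ and $\sigma,\tau\in T$
with
\[
\varphi(f)=\alpha f(\sigma)-\beta f(\tau)\qquad(f\in\Aff(T)).
\]
Let $a\in\Ped(B)_+$. Lemma \ref{Lsand}, applied to $g=\wh{f_{1/n}(a)}-1/n$,
shows that $d(a)$ is a pointwise limit of functions in $R$. So
$\alpha d_\sigma(a)=\beta d_\tau(a)$. By (F1), $\alpha\sigma=\beta\tau$.
Evaluating at $e_0$ gives $\alpha=\beta$, and thus $\varphi=0$.

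By Lemma \ref{Lhalf}(ii) and the Hahn--Banach theorem, $\overline G=\Aff(T)$.
By Lemma \ref{Lrank}, every nonzero element of $\LAff_+(\QT(A))$ now agrees on
$T$ with some $\Gamma([a])$. By homogeneity the two agree on $\QT(A)$.
\end{proof}

\noindent{\bf The proof of Theorem \ref{MT}.}
Since $A$ has strict comparison and is not purely infinite, $\QT(A)\ne\{0\}$.
Theorems \ref{T12} and \ref{T21} give the equivalence of (1) and (2), and $A$ has
stable rank one by Theorem \ref{MT2}.\qed

\medskip

\noindent{\bf The proof of Corollary \ref{CM}.}
By Theorem \ref{MT2}, $A$ has stable rank one. So (1) holds by
\cite[Theorem 7.14]{APRT}, and (2) follows from Theorem \ref{T12}.\qed

\end{document}
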